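\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{babel}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\mob}{mob}

\title[Progression-free sets in classical groups]{A power saving in Szemer\'edi's theorem for classical groups via hypercontractivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study subsets of finite groups that contain no $k$ distinct elements of the form $x,xg,\ldots,xg^{k-1}$. We show that for every $k$ there exists $c>0$ such that in a finite simple classical group $G$ of sufficiently large rank, every such set has fewer than $|G|^{1-c}$ elements. The exponent depends neither on the rank nor on the field. Thus, these groups satisfy an analogue of the cap set theorem for progressions of every length. In $\SL_n(q)$ we also count the progressions asymptotically in all pseudorandom sets of density at least $q^{-cn^2}$, far below the range $q^{-O(n)}$ in which quasirandomness alone can be used.

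The proof has two parts. The first is a Cauchy--Schwarz argument which, together with the character bounds of Larsen and Tiep, shows that representations of large dimension contribute little to the number of progressions. The second derives, from the hypercontractive inequality of Evra, Kindler, and Lifshitz, that a sparse pseudorandom set has the same low-level Fourier coefficients as a function with small high moments.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the quantitative side of Szemer\'edi's theorem in non-abelian groups. We show that in classical groups of large rank, a polynomially small density already forces progressions of any fixed length.

\subsection{Progression-free sets in finite groups}

A \emph{$k$-term progression} in a group $G$ is a sequence $x,xg,\ldots,xg^{k-1}$ of distinct elements. We write $r_k(G)$ for the largest size of a subset of $G$ that contains no such progression. By a \emph{power saving} for a family of groups we mean a bound $r_k(G)\le |G|^{1-c}$, with the same $c>0$ throughout the family.

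Szemer\'edi's theorem~\cite{Sz} gives $r_k(G)=o(|G|)$ for cyclic groups. Quasipolynomial bounds were obtained by Kelley and Meka~\cite{KM} for $k=3$, and were recently announced for all $k$ in~\cite{OAI}. Behrend's construction~\cite{Be} shows that cyclic groups admit no power saving. In contrast, the cap set theorem of Ellenberg and Gijswijt~\cite{EG}, which builds on the work of Croot, Lev, and Pach~\cite{CLP}, gives a power saving for $k=3$ in the groups $\F_p^n$, where $p$ is a fixed odd prime. Extending it to $k\ge4$ is a well known open problem. To our knowledge, no power saving with $k\geq 4$ has been published for any infinite family of groups.

Two approaches are available in non-abelian groups. The first is to pass to a coset of a large abelian or nilpotent subgroup (see~\cite{Sa,So}). For $G=\SL_n(q)$ and $k=3$, this gives a power saving in each fixed odd characteristic, with an exponent that tends to zero as the characteristic grows. For $k\ge 4$ it runs into the open problem above.

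The second approach is quasirandomness. Gowers~\cite{Go08} asked whether progressions equidistribute in groups that have no nontrivial representation of small dimension. For $k=3$, this was proved by Tao~\cite{Tao} in $\SL_n(q)$ with $n$ fixed, by Peluse~\cite{Pe} in non-abelian finite simple groups, and by Bhangale, Harsha, and Roy~\cite{BHR} in general. Tao conjectured that his theorem extends to longer progressions. Results of this type apply only to sets whose density is at least a negative power of the smallest dimension of a nontrivial representation. In $\SL_n(q)$ this means density $q^{-O(n)}$, whereas a power saving that is uniform in $n$ requires handling density $q^{-cn^2}$.

\subsubsection{Our results}

We prove a power saving for every $k$, uniformly in the rank and in the field.

\begin{thm}\label{thm:main}
For any $k\ge3$ there exist $c>0$ and $n_0$ such that the following holds. Let $G$ be a finite simple classical group, over any finite field, whose natural module has dimension greater than $n_0$. Then
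\[
r_k(G)<|G|^{1-c}.
\]
\end{thm}

For instance, the theorem applies to the groups $\SL_n(2)$, and more generally, to all but finitely many of the finite simple groups of Lie type over any given field. Its uniformity appears to be new even for $k=3$. We deduce it from a polynomial lower bound on the number of progressions.

\begin{thm}\label{thm:count}
For any $k\ge3$ there exist $c,C>0$ and $n_0$ such that the following holds for all $n>n_0$ and all prime powers $q$. Let $G=\SL_n(q)$, and let $A\subseteq G$ have density $\alpha=|A|/|G|\ge|G|^{-c}$. Then for at least $\frac14\alpha^{C}|G|^2$ pairs $(x,g)\in G^2$, the elements $x,xg,\ldots,xg^{k-1}$ are distinct and belong to $A$.
\end{thm}

Both theorems are optimal up to the values of the constants. Indeed, keeping each element of a group $G$ with probability $(2|G|)^{-1/(k-1)}$ and deleting one element from each surviving progression shows that $r_k(G)\ge\frac14|G|^{1-1/(k-1)}$, and a subgroup of density $\alpha$ contains at most $\alpha^2|G|^2$ progressions. We make no attempt to optimize the dependence on $k$. Our proof needs the rank to be large in terms of $k$, and it does not give a power saving in the alternating groups.

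\subsection{Counting progressions in spread sets}

From now on $G=\SL_n(q)$, unless stated otherwise. Expectations, inner products, and norms are taken with respect to uniform probability measures. Constants never depend on $q$.

Given a decomposition $\F_q^n=Y\oplus Z$ with $\dim Z=t$, the elements of $G$ that preserve $Y$ and fix $Z$ pointwise form a subgroup isomorphic to $\SL_{n-t}(q)$. We call it a \emph{standard subgroup} of codimension $t$, and we call its left cosets \emph{$t$-umvirates} (these are the `good umvirates' of~\cite{EKL}). A function $f\colon G\to[0,\infty)$ is \emph{$\delta$-spread} if
\[
\E_{x\in U}f(x)\le q^{\delta nt}\,\E f
\]
for all $0\le t\le n$ and all $t$-umvirates $U$. A set is $\delta$-spread if its indicator is. Taking $t=n$, we see that a $\delta$-spread function satisfies $\|f\|_\infty\le q^{\delta n^2}\E f$.

We are able to prescribe the conjugacy class of the ratio $g$. For $s\in G$ write
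\[
\Lambda_s(f_0,\ldots,f_{k-1})=\E_{x\in G,\,g\in s^G}\prod_{i=0}^{k-1}f_i(xg^i)=\E_{a,b\in G}\prod_{i=0}^{k-1}f_i(as^ib),
\]
where the two forms are related by $x=ab$ and $g=b^{-1}sb$. We say that $s$ is \emph{$k$-generic} if there is a subspace $S\le\F_q^n$ of dimension $\lfloor n/(16k+4)\rfloor$ for which the sum $S+sS+\cdots+s^{4k}S$ is direct. This property is invariant under conjugation, and almost all elements have it (Lemma~\ref{lem:generic}).

\begin{thm}\label{thm:spread}
For any $k\ge3$ there exist $\delta,c>0$ and $n_0$ such that the following holds for all $n>n_0$. Let $f_0,\ldots,f_{k-1}$ be $\delta$-spread functions on $G$ of mean $1$. Then for every $k$-generic $s\in G$,
\[
|\Lambda_s(f_0,\ldots,f_{k-1})-1|\le q^{-cn}.
\]
Moreover, $\bigl|\E_{x,g\in G}\prod_{i=0}^{k-1}f_i(xg^i)-1\bigr|\le q^{-cn}$.
\end{thm}

If $|f|\le1$ and $n$ is large, then $2+f$ is $\delta$-spread. By multilinearity, Theorem~\ref{thm:spread} therefore answers Gowers's question for progressions of length $k$ in $\SL_n(q)$ with $n>n_0(k)$. (Tao's conjecture also covers small $n$, and asks for equidistribution for most individual values of $g$. We do not address these two points.) The main content of the theorem is that it applies to spread sets of density $q^{-\Omega(n^2)}$. For the equation $xy=z$, a counting theorem in this range was proved by Evra, Kindler, and Lifshitz~\cite{EKL}. In symmetric groups, Keevash and Lifshitz~\cite{KL} used hypercontractivity to prove an analogue of Roth's theorem.

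\subsection{Our methods: Box norms, character bounds, and hypercontractivity}

We use the technique of balancing hypercontractive estimates for spread sets against character bounds for a conjugacy class, which Keller, Lifshitz, and Sheinfeld~\cite{KLS} applied to the two-term pattern $x,xg$ in alternating groups. For two terms, the count is diagonalized by the isotypic decomposition and $L^2$ estimates suffice. For longer progressions there is no such formula, and we need two substitutes.

Write $\widehat G$ for the set of irreducible characters of $G$, and $f^{=\chi}$ for the orthogonal projection of $f$ onto the span of the matrix coefficients of $\chi$. The first substitute says that characters of large degree have little effect on $\Lambda_s$.

\begin{prop}\label{prop:control}
For any $k\ge3$ there exist $c,C>0$, $P\ge2$, and $n_0$ such that the following holds for all $n>n_0$ and $D\geq 1$. Let $s\in G$ be $k$-generic, and let $f_0,\ldots,f_{k-1}\colon G\to\R$. Suppose that for some $j$ we have $f_j^{=\chi}=0$ whenever $\chi(1)<D$. Then
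\[
|\Lambda_s(f_0,\ldots,f_{k-1})|\le CD^{-c}\prod_{i=0}^{k-1}\|f_i\|_P.
\]
\end{prop}

To prove it, we move the pair $(a,b)$ using $k$ variables $\gamma_1,\ldots,\gamma_k$ from a standard subgroup, in such a way that $as^ib$ does not depend on $\gamma_i$ for $1\le i\le k$. The remaining term $ab$ then depends only on the nested products $\gamma_1\cdots\gamma_k$, $\gamma_2\cdots\gamma_{k-1}$, and so on. We bound the box norm of such a function by removing the two outer variables at each step.

The second substitute provides the $L^P$ bounds that Proposition~\ref{prop:control} requires. Let $\cL_d=\cL_d(G)$ be the real span of the functions of $x\in G$ that depend only on the restriction $x|_W$ to some subspace $W$ of dimension at most $d$.

\begin{prop}\label{prop:model}
For any $0<\epsilon<1$ and $P\ge2$ there exist $\delta,\theta>0$ and $n_0$ such that the following holds for all $n>n_0$ and $1\le d\le\theta n$. For every $\delta$-spread function $f$ on $G$ of mean $1$, there is a function $f^{[d]}\colon G\to\R$ with
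\[
f-f^{[d]}\perp\cL_d\qquad\text{and}\qquad\|f^{[d]}\|_P\le q^{\epsilon nd}.
\]
\end{prop}

Hypercontractivity is known on the space of all matrices, and an $L^2$ consequence of it is transferred to $G$ in~\cite{EKL} by an orthogonality argument. For $P>2$, the difficulty is that a polynomial which is small on $G$ may be very large on the singular matrices. We overcome it by passing to rectangular matrices, almost all of which have full rank.

\subsubsection*{Sketch of proof for Theorem~\ref{thm:spread}}
We write each $f_i$ as $1$ plus a telescoping sum of the differences $f_i^{[d]}-f_i^{[d-1]}$. The $d$th difference has $L^P$ norm at most $2q^{\epsilon nd}$, and by a theorem of Guralnick, Larsen, and Tiep, it involves only characters of degree at least $q^{nd/4}$. We expand $\Lambda_s$ accordingly. By Proposition~\ref{prop:control}, a term whose largest index is $d\ge1$ is $O(q^{k\epsilon nd-cnd/4})$. When $\epsilon$ is small, these terms have a negligible sum and only the constant term remains.

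\subsection*{Structure of the paper}
Section~\ref{sec:prelim} states the results that we use from the literature. Proposition~\ref{prop:model} is proved in Section~\ref{sec:model} and Proposition~\ref{prop:control} is proved in Section~\ref{sec:control}; these two sections are independent of each other. Theorems~\ref{thm:main},~\ref{thm:count}, and~\ref{thm:spread} are proved in Section~\ref{sec:proofs}.

\section{Preliminaries on characters and on hypercontractivity}\label{sec:prelim}

Functions are real-valued unless stated otherwise. The \emph{weight} of a linear combination is the sum of the absolute values of its coefficients. For subspaces $W\le W'$ with $\dim W'/W=i$, we write $\mob(W,W')=(-1)^iq^{i(i-1)/2}$ for the M\"obius function of the lattice of subspaces. We often use the fact that $\F_q^r$ has at most $q^{rd}$ subspaces of dimension at most $d$. The pointwise stabilizer of a subspace $W$ in a group $H$ is denoted by $H_W$.

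\subsection{Levels of characters}

The \emph{level} of $\chi\in\widehat G$ is the least $d$ for which $\chi$ occurs in the permutation representation of $G$ on $(\F_q^n)^d$. The matrix entries of this representation span $\cL_d$. Hence $\dim\cL_d\le q^{2nd}$, and the complexification of $\cL_d$ is the sum of the isotypic components of level at most $d$.

\begin{thm}[{\cite[Theorem 1.3]{GLT}}]\label{thm:GLT}
Let $n\ge3$, and let $\chi\in\widehat G$ have level $j$. Then $\chi(1)\ge q^{j(n-j)}/(q-1)$. If $j\ge n/2$, then $\chi(1)\ge q^{n^2/4-2}/(q-1)$.
\end{thm}

In particular, for $n\ge8$ and $1\le d\le n/2$,
\begin{equation}\label{eq:degree}
\text{every character of level at least $d$ has degree at least } q^{nd/4}.
\end{equation}
We also need two crude estimates.

\begin{lem}\label{lem:crude}
Let $1\le d<n$.
\begin{enumerate}
\item There is $\nu\in\cL_d$ with $\|\nu\|_2\le q^{nd}$, such that $h(x)=\E_{t\in G}\nu(t)h(xt)$ for all $h\in\cL_d$ and $x\in G$.
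\item Every $h\in\cL_d$ is a linear combination, of weight at most $q^{4nd}\|h\|_1$, of indicators $1[x|_W=T]$ with $\dim W=d$ and $T\colon W\to\F_q^n$ injective.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take $\nu=\sum\chi(1)\overline\chi$, where the sum is over the characters of level at most $d$. Then $\|\nu\|_2^2=\dim\cL_d$. It follows that $\|h\|_\infty\le q^{nd}\|h\|_2$ for all $h\in\cL_d$, and hence also that $\|h\|_2\le q^{nd}\|h\|_1$.

For (2), put $E_Wh(x)=\E_{t\in G_W}h(xt)$, which is a function of $x|_W$. By Schur's lemma, the average of $E_W$ over all $d$-dimensional $W$ acts on the matrix coefficients of an irreducible representation $\rho$ as the scalar $\dim\rho^{G_W}/\dim\rho$. If $\rho$ has level at most $d$, then $\dim\rho\le q^{nd}$, and $\rho^{G_W}\ne0$ by Frobenius reciprocity. Thus $h$ is the average over $W$ of $E_Wh'$, for some $h'\in\cL_d$ with $\|h'\|_2\le q^{nd}\|h\|_2$. We have $\|h'\|_\infty\le q^{3nd}\|h\|_1$, and for each $W$ there are at most $q^{nd}$ maps $T$. The assertion follows.
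\end{proof}

\subsection{Character bounds and the Witten zeta function}

The \emph{support} of a matrix $g$ is $\supp(g)=\min_\lambda\rank(g-\lambda)$, where $\lambda$ ranges over the algebraic closure of $\F_q$. We use the following bound of Larsen and Tiep.

\begin{thm}[{\cite[Theorem 5.5]{LT}}]\label{thm:LT}
There is an absolute constant $\sigma_0>0$ such that for all $n\ge3$, $g\in\SL_n(q)$, and irreducible characters $\chi$ of $\SL_n(q)$,
\[
|\chi(g)|/\chi(1)\le\chi(1)^{-\sigma_0\supp(g)/n}.
\]
\end{thm}

Liebeck and Shalev showed that for any fixed $z>1$, the Witten zeta function $\sum_\chi\chi(1)^{-z}$ of a finite quasisimple group tends to $1$ as the order of the group grows. We need only the following special case.

\begin{thm}[{\cite[Theorem 1.1]{LS}}]\label{thm:LS}
For all sufficiently large $n$ and all $q$, we have $\sum_{\chi\in\widehat G}\chi(1)^{-2}\le2$.
\end{thm}

\subsection{Hypercontractivity on spaces of linear maps}

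Let $V,W$ be finite-dimensional vector spaces over $\F_q$, and fix a nontrivial additive character $\psi$ of $\F_q$. The characters of $\Hom(V,W)$ are the functions $X\mapsto\psi(\tr(MX))$ with $M\in\Hom(W,V)$, and the \emph{rank} of such a character is the rank of $M$. For a function $F$ on $\Hom(V,W)$, we write $F^{=d}$ and $F^{\le d}$ for its projections onto the characters of rank $d$ and of rank at most $d$. We say that $F$ has \emph{degree at most $d$} if $F=F^{\le d}$. The indicator $1[Xv=w]$ has degree at most $1$, and the degree of a product is at most the sum of the degrees.

A \emph{restriction of order $t$} is an affine subspace
\[
U=\{X:\ (X-T)V'=0,\ (X-T)V\subseteq W'\},
\]
where $T\in\Hom(V,W)$, $V'\le V$, $W'\le W$, and $\dim V'+\codim W'=t$. We identify $U$ with $\Hom(V/V',W')$ by subtracting $T$, and write $F_U$ for $F$ restricted to $U$. Orders add up when restrictions are composed. On $U$, a character of rank $i$ becomes a multiple of a character whose rank is between $i-t$ and $i$.

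The following inequality is due to Evra, Kindler, and Lifshitz. The case $\ell=4$ goes back to Ellis, Kindler, and Lifshitz~\cite{ElKL}.

\begin{thm}[{\cite[Theorem 1.13]{EKL}}]\label{thm:EKL}
Let $\ell\geq 4$ be a power of $2$, and let $F$ be a function of degree at most $d$ on $\Hom(V,W)$. If $\|F_U\|_2\le B$ for all restrictions $U$ of order at most $d$, then $\|F\|_\ell\le q^{200d^2\ell}B$.
\end{thm}

\section{From hypercontractivity to $L^P$ bounds for spread functions}\label{sec:model}

In this section we prove Proposition~\ref{prop:model}. Let $P'\in(1,2]$ be the exponent conjugate to $P$. We will show that, under the hypotheses of the proposition,
\begin{equation}\label{eq:dual}
|\langle f,h\rangle|\le q^{\epsilon nd}\|h\|_{P'}\qquad\text{for all }h\in\cL_d.
\end{equation}
The proposition then follows by duality, as in the proofs of the dense model theorem in~\cite{Go10,RTTV}.

\subsection{A level-$d$ inequality for high moments}

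We begin with a variant of the level-$d$ inequality of~\cite[Theorem 1.14]{EKL}.

\begin{lem}\label{lem:level}
Let $\dim V\le n$ and $R\ge1$. Let $F$ be a function on $\Hom(V,\F_q^n)$ such that $\|F_U\|_1\le R^t$ for every $t\ge0$ and every restriction $U$ of order $t$. Then for every $d\ge1$ and every power of two $\ell\ge4$,
\[
\|F^{\le d}\|_\ell\le q^{415d^2\ell}R^{2d+n/\ell}.
\]
\end{lem}

\begin{proof}
Let $\Theta$ be the maximum of $R^{-t}\|(F_U)^{=j}\|_2$ over all $j\le d$, all $t$, and all restrictions $U$ of order $t$. We claim that for all such $j,t,U$,
\begin{equation}\label{eq:theta}
\|(F_U)^{=j}\|_\ell\le q^{207d^2\ell}R^{t+d}\Theta.
\end{equation}
Write $H=F_U$. On the domain of $H$, define $\mathcal TH(X)=\E_{w,\xi}H(X+w\xi)$, where $w$ is a uniform vector and $\xi$ is a uniform linear functional. This operator multiplies each character of rank $i$ by $q^{-i}$. Let
\[
\pi(z)=\prod_{0\le i\le2d,\ i\ne j}\frac{z-q^{-i}}{q^{-j}-q^{-i}}.
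\]
Then $\pi(\mathcal T)H$ is a linear combination of translates of $H$, of weight at most $(2q^{2d})^{2d}\le q^{6d^2}$, and $\pi(\mathcal T)H-H^{=j}$ involves only characters of rank greater than $2d$. Consequently, for every restriction $U'$ of order at most $d$ inside $U$,
\[
(H^{=j})_{U'}=\bigl((\pi(\mathcal T)H)_{U'}\bigr)^{\le d}.
\]
A translate of $H$, restricted to $U'$, is a restriction of $F$ of order at most $t+d$. Hence
\[
\|(H^{=j})_{U'}\|_2\le q^{6d^2}\sqrt{d+1}\,R^{t+d}\Theta\le q^{7d^2}R^{t+d}\Theta,
\]
and Theorem~\ref{thm:EKL} gives~\eqref{eq:theta}.

A single point is a restriction of order $\dim V$, so $\|F\|_\infty\le R^n$. If $\ell'$ is conjugate to $\ell$ and $U$ has order $t$, then
\[
\|F_U\|_{\ell'}\le\|F_U\|_1^{1-1/\ell}\|F\|_\infty^{1/\ell}\le R^{t+n/\ell}.
\]
For $j,t,U$ that attain $\Theta$, H\"older's inequality and~\eqref{eq:theta} give
\[
R^{2t}\Theta^2=\langle F_U,(F_U)^{=j}\rangle\le q^{207d^2\ell}R^{2t+d+n/\ell}\Theta.
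\]
Thus $\Theta\le q^{207d^2\ell}R^{d+n/\ell}$. We conclude by summing~\eqref{eq:theta}, with $t=0$, over $j\le d$.
\end{proof}

\subsection{From the group to rectangular matrices}

The next lemma allows us to assume in~\eqref{eq:dual} that $h$ ignores $r$ columns of its input, in a suitable basis. The cost is $q^{O(rd)}$, so we can afford to take $r$ to be a small multiple of $n$.

\begin{lem}\label{lem:columns}
Let $2\le2d\le r\le n/2$ and $h\in\cL_d$. Then $h$ is a linear combination, of weight at most $q^{16rd}$, of functions $h'$ with the following two properties: $h'$ is an average of right translates of $h$, and $h'(x)$ depends only on $x|_V$ for some subspace $V=V(h')$ of codimension at least $r$.
\end{lem}

\begin{proof}
Write $\F_q^n=Y\oplus Z$ with $\dim Y=2r$, and let $L\cong\SL_{2r}(q)$ be the standard subgroup that acts on $Y$ and fixes $Z$.

\medskip\noindent\emph{Step 1: Invariance under a stabilizer in $L$.}
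For each $x$, the function $t\mapsto h(xt)$ belongs to $\cL_d(L)$. Apply Lemma~\ref{lem:crude}(1) in $L$, and expand the resulting kernel $\nu$ by Lemma~\ref{lem:crude}(2). This expresses $h$ as a linear combination, of weight at most $q^{10rd}$, of functions of the form
\[
h_1(x)=\E_{t\in L}\bigl[h(xt)\,\big|\,t|_{W}=T\bigr],
\]
where $W\le Y$ has dimension $d$ and $T\colon W\to Y$ is injective. Put $W_1=T(W)$. The set $\{t\in L:t|_W=T\}$ is a coset $L_{W_1}t_0$, and so $h_1$ is invariant under right multiplication by $L_{W_1}$.

\medskip\noindent\emph{Step 2: Invariance under a unipotent subgroup.}
For $M\in\Hom(Y,Z)$, extended by zero on $Z$, put $u_M=1+M\in G$. Since $h_1\in\cL_d$, the function $\phi(M)=h_1(xu_M)$ has degree at most $d$. We claim that every such function satisfies
\[
\phi(0)=\sum_{W_2\le W'\le Y,\ \dim W'\le d}\mob(W_2,W')\,\E\bigl[\phi(M)\,\big|\,M|_{W_2}=0\bigr].
\]
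It suffices to check this for a character $M\mapsto\psi(\tr(BM))$ with $\rank B\le d$. In this case the conditional expectation equals $1[\im B\le W_2]$, so the sum over $W_2$ equals $1[W'=\im B]$, and the total is $1$.

Thus $h_1$ is a linear combination, of weight at most $q^{2rd}q^{2d^2}\le q^{6rd}$, of functions
\[
h'(x)=\E\bigl[h_1(xu_M)\,\big|\,M|_{W_2}=0\bigr],\qquad\dim W_2\le d.
\]
Each $h'$ is invariant under right multiplication by the elements $u_M$ with $M|_{W_2}=0$. It is also invariant under right multiplication by any $t\in L_{W_1+W_2}$, since $tu_M=u_{Mt^{-1}}t$. Put $V=Z+W_1+W_2$, which has codimension at least $2r-2d\ge r$. Every element of $G_V$ has the form $u_Mt$ with $M|_{W_1+W_2}=0$ and $t\in L_{W_1+W_2}$. Hence $h'$ is right $G_V$-invariant, which means that it depends only on $x|_V$.
\end{proof}

We now extend such a function to the non-injective maps, keeping control of both its degree and its norm.

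\begin{lem}\label{lem:extend}
Let $1\le d<r\le\codim V$, and let $J$ be an integer with $28nd/r\le J\le r/4$. Suppose that $h\in\cL_d$ depends only on $x|_V$. Then there is a function $H$ of degree at most $d+J$ on $\Hom(V,\F_q^n)$, such that $H(x|_V)=h(x)$ for all $x\in G$ and $\|H\|_{P'}\le2\|h\|_{P'}$.
\end{lem}

\begin{proof}
We first construct a crude extension. Consider an indicator $1[x|_W=T]$ as in Lemma~\ref{lem:crude}(2), and write $W=W_0\oplus W_1$ with $W_0=W\cap V$. Let $X\colon V\to\F_q^n$ be injective. Since $\dim(V+W)<n$, a uniform $x\in G$ with $x|_V=X$ maps a fixed basis of $W_1$ to a uniform tuple that is linearly independent modulo $X(V)$. The number $N$ of such tuples does not depend on $X$. Hence
\begin{align*}
\Pr\bigl[x|_W=T\,\big|\,x|_V=X\bigr]&=\frac1N\,1[X|_{W_0}=T|_{W_0}]\cdot1[T(W_1)\cap X(V)=0]\\
&=\frac1N\,1[X|_{W_0}=T|_{W_0}]\sum_{Y\le T(W_1)}\mob(0,Y)\,1[Y\le X(V)].
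\end{align*}
If $y_1,\ldots,y_i$ is a basis of $Y$, then for injective $X$ we have
\[
1[Y\le X(V)]=\sum_{v_1,\ldots,v_i\in V}1[Xv_1=y_1,\ldots,Xv_i=y_i].
\]
After this substitution, the formula defines a function on all of $\Hom(V,\F_q^n)$. Its degree is at most $d$, and it is bounded by $q^{2d^2+nd}\le q^{3nd}$. Now expand $h$ by Lemma~\ref{lem:crude}(2) and take the conditional expectation given $x|_V$. We obtain a function $H_0$ of degree at most $d$, with $H_0(x|_V)=h(x)$ and $\|H_0\|_\infty\le q^{7nd}\|h\|_1$.

Next, put $H=\Omega H_0$, where
\[
\Omega(X)=\prod_{j=1}^J\frac{q^j-|\ker X|}{q^j-1}.
\]
As $|\ker X|=\sum_{v\in V}1[Xv=0]$, the function $\Omega$ has degree at most $J$. It equals $1$ on the injective maps, vanishes when $1\le\dim\ker X\le J$, and is at most $q^{iJ}$ in absolute value when $\dim\ker X=i>J$. By a union bound, $\Pr[\dim\ker X\ge i]\le q^{i\dim V-in}\le q^{-ri}$. Therefore
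\[
\E\bigl[\Omega^2\cdot1[\ker X\ne0]\bigr]\le\sum_{i>J}q^{i(2J-r)}\le\sum_{i>J}q^{-ir/2}\le q^{-rJ/2}.
\]
The injective maps contribute at most $\|h\|_{P'}$ to $\|H\|_{P'}$. Since $P'\le2$, the other maps contribute at most $q^{7nd-rJ/4}\|h\|_1\le\|h\|_{P'}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Put
\[
r=\lceil\epsilon n/40\rceil,\qquad J=\lceil1120d/\epsilon\rceil,\qquad B=1200/\epsilon,\qquad\beta=\frac{\epsilon}{8000B^2}.
\]
Then $J\ge28nd/r$ and $d+J\le Bd$. Choose $\theta>0$ so small that $d\le\theta n$ implies $4J\le r$ and $\beta n/d\ge\max(P,4)$. Let $\ell$ be the power of two with $\beta n/d\le\ell<2\beta n/d$. Choose $\delta>0$ with $\delta(2B+1/\beta)\le\epsilon/8$, and put $R=q^{\delta n}$.

Let $V$ be a subspace of codimension at least $r$. Sample $x\in G$ with density $f$, and let $F$ be the density of $x|_V$ with respect to the uniform measure on $\Hom(V,\F_q^n)$. We claim that $\|F_U\|_1\le4R^t$ for every restriction $U$ of order $t$. At least a quarter of the maps in $\Hom(V,\F_q^n)$ are injective, and $G$ acts transitively on those maps. Hence it suffices to show that $f$ has average at most $R^t$ on the set $\{x\in G:x|_V\in U\}$, whenever this set is nonempty.

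Let $V',W'$ be the subspaces that define $U$, and partition the set according to the map $\F_q^n\to\F_q^n/W'$ induced by $x$. The part that contains $x_0$ is the coset $x_0\Gamma$ of the subgroup
\[
\Gamma=\{g\in G_{V'}:\ \im(g-1)\le x_0^{-1}W'\}.
\]
Choose $Y\le x_0^{-1}W'$ of dimension $\max(n-t,0)$ with $Y\cap V'=0$, and a complement $Z$ of $Y$ that contains $V'$. The corresponding standard subgroup lies in $\Gamma$. Thus $x_0\Gamma$ is a disjoint union of $\min(t,n)$-umvirates, and the claim follows from the spreadness of $f$.

Applying Lemma~\ref{lem:level} to $F/4$, we get
\[
\|F^{\le d+J}\|_P\le4q^{830B^2\beta nd}\,q^{\delta(2B+1/\beta)nd}\le4q^{\epsilon nd/4}.
\]
If $h'\in\cL_d$ depends only on $x|_V$ and $H$ is its extension from Lemma~\ref{lem:extend}, then
\[
|\langle f,h'\rangle|=|\langle F,H\rangle|=|\langle F^{\le d+J},H\rangle|\le8q^{\epsilon nd/4}\|h'\|_{P'}.
\]
An average of right translates of $h\in\cL_d$ lies in $\cL_d$ and has $L^{P'}$ norm at most $\|h\|_{P'}$. By Lemma~\ref{lem:columns}, every $h\in\cL_d$ therefore satisfies
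\[
|\langle f,h\rangle|\le8q^{16rd+\epsilon nd/4}\|h\|_{P'}\le q^{\epsilon nd}\|h\|_{P'},
\]
provided that $n$ is sufficiently large. This is~\eqref{eq:dual}. By the Hahn--Banach theorem, the functional $h\mapsto\langle f,h\rangle$ on $\cL_d$ extends to $L^{P'}(G)$ with norm at most $q^{\epsilon nd}$. We take $f^{[d]}$ to be the function that represents this extension.
\end{proof}

\section{Upper bounding the contribution of characters of large degree}\label{sec:control}

In this section we prove Proposition~\ref{prop:control}. Constants may depend on $k$, and on nothing else. For $X,Y\in[0,1]$ we write $X\preceq Y$ if $X\le CY^c$ for some constants $C>0$ and $0<c\le1$. This relation is transitive, and by Jensen's inequality it is preserved under averaging.

\subsection{Box norms of functions of nested products}

Let $K$ be a finite group with $\sum_{\chi\in\widehat K}\chi(1)^{-2}\le2$. For $F\colon K^k\to[-1,1]$, put
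\[
\Box_k(F)=\E_{\gamma_1^0,\gamma_1^1,\ldots,\gamma_k^0,\gamma_k^1\in K}\prod_{\omega\in\{0,1\}^k}F(\gamma_1^{\omega_1},\ldots,\gamma_k^{\omega_k}),
\]
where the superscripts are indices. Suppose that $a_1,\ldots,a_k$ are complex functions on $K^k$, bounded by $1$, and that $a_i$ does not depend on the $i$th variable. Then $k$ applications of the Cauchy--Schwarz inequality give the standard bound (see~\cite{BNS})
\begin{equation}\label{eq:box}
\bigl|\E[Fa_1\cdots a_k]\bigr|^{2^k}\le\Box_k(F).
\end{equation}

Let $\kappa$ be the density of the commutator of two independent uniform elements of $K$. By Frobenius's formula, $\kappa=\sum_\chi\chi/\chi(1)$. Hence $\|\kappa\|_2^2\le2$, and
\begin{equation}\label{eq:kappa}
\E[\kappa B]\le2(\E B)^{1/2}\qquad\text{for all }B\colon K\to[0,1].
\end{equation}
For $\phi\colon K\to[-1,1]$, define
\begin{align*}
N(\phi)&=\E_t\bigl(\E_y\phi(y)\phi(yt)\bigr)^2=\E_t\bigl(\E_y\phi(y)\phi(ty)\bigr)^2,\\
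Q(\phi)&=\E_{y,t}\kappa(t)\phi(y)\phi(yt)=\E_{y,t}\kappa(t)\phi(y)\phi(ty)=\sum_{\chi\in\widehat K}\frac{\|\phi^{=\chi}\|_2^2}{\chi(1)^2}.
\end{align*}
The two expressions for $N(\phi)$ agree because both equal $\Box_2$ of the function $\phi(\gamma_1\gamma_2)$. By Plancherel's formula, the submultiplicativity of the Hilbert--Schmidt norm, and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:NQ}
N(\phi)\le\sum_{\chi\in\widehat K}\frac{\|\phi^{=\chi}\|_2^4}{\chi(1)}\le Q(\phi)^{1/2}.
\end{equation}

The next lemma is our induction step. The averaging over a conjugacy class in its proof is similar to Austin's treatment~\cite{Au} of the pattern $(g,x,gx,xg)$.

\begin{lem}\label{lem:step}
Let $\phi_y\colon K\to[-1,1]$, for $y\in K$, be arbitrary functions. Choose $a_0,a_1,b_0,b_1\in K$ independently and uniformly, and put
\[
\Phi(y)=\prod_{i,j\in\{0,1\}}\phi_y(a_iyb_j).
\]
Then $\E N(\Phi)\preceq\E_yN(\phi_y)$.
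\end{lem}

\begin{proof}
We have $\E Q(\Phi)=\E_{y,t}\kappa(t)B(y,t)$, where
\[
B(y,t)=\E_{b_0,b_1}\Bigl(\E_a\prod_{j\in\{0,1\}}\phi_y(ayb_j)\phi_{yt}(aytb_j)\Bigr)^2\in[0,1].
\]
By~\eqref{eq:kappa} and~\eqref{eq:NQ}, it suffices to prove that $\E_tB(y,t)\preceq N(\phi_y)$ for each fixed $y$.

Substitute $z=ayb_0$, $b=b_0$, and $e=b_0^{-1}b_1$, and write $t^b=b^{-1}tb$. Then
\[
B(y,t)=\E_{e,b}\bigl(\E_zu_e(z)v_{e,t}(zt^b)\bigr)^2,
\]
where $u_e(z)=\phi_y(z)\phi_y(ze)$ and $v_{e,t}(z)=\phi_{yt}(z)\phi_{yt}(ze)$. For fixed $e$ and $t$, the average over $b$ equals
\[
\E_{z,z'}\Bigl[v_{e,t}(z)v_{e,t}(z')\,\E_b\,u_e\bigl(z(t^b)^{-1}\bigr)u_e\bigl(z'(t^b)^{-1}\bigr)\Bigr].
\]
By the Cauchy--Schwarz inequality in $(z,z')$, its square is at most
\[
\E_{b,b'}\Bigl(\E_zu_e(z)u_e\bigl(z\,t^b(t^{b'})^{-1}\bigr)\Bigr)^2.
\]
The function $u_e$ does not depend on $t$, and for uniform $t,b,b'$ the element $t^b(t^{b'})^{-1}$ has density $\kappa$. Averaging over $t$ and $e$, and using~\eqref{eq:kappa} and~\eqref{eq:NQ}, we get
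\[
\E_tB(y,t)\preceq\E_eN(u_e)\preceq\E_eQ(u_e).
\]
Finally, the second expression for $Q$ and one more use of~\eqref{eq:kappa} give
\[
\E_eQ(u_e)=\E_t\kappa(t)\bigl(\E_z\phi_y(z)\phi_y(tz)\bigr)^2\preceq N(\phi_y).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:nested}
Let $k\ge1$, $h=\lceil k/2\rceil$, and $\phi\colon K^h\to[-1,1]$. Define $F\colon K^k\to[-1,1]$ by $F(\gamma_1,\ldots,\gamma_k)=\phi(y_0,\ldots,y_{h-1})$, where $y_i=\gamma_{i+1}\gamma_{i+2}\cdots\gamma_{k-i}$. Then
\[
\Box_k(F)\preceq\E_{y_1,\ldots,y_{h-1}\in K}N\bigl(\phi(\,\cdot\,,y_1,\ldots,y_{h-1})\bigr).
\]
\end{lem}

\begin{proof}
For $k=1$ we have $\Box_1(F)=(\E\phi)^2\le N(\phi)^{1/2}$, and for $k=2$ we have $\Box_2(F)=N(\phi)$. Let $k\ge3$, so that $y_0=\gamma_1y_1\gamma_k$. Fix $\gamma_1^0,\gamma_1^1,\gamma_k^0,\gamma_k^1$, and put
\[
\phi'(y_1,\ldots,y_{h-1})=\prod_{i,j\in\{0,1\}}\phi(\gamma_1^iy_1\gamma_k^j,y_1,\ldots,y_{h-1}).
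\]
Let $F'$ be the corresponding function of $\gamma_2,\ldots,\gamma_{k-1}$. Then $\Box_k(F)=\E\,\Box_{k-2}(F')$, where the expectation is over the four fixed elements. By induction,
\[
\Box_k(F)\preceq\E\,\E_{y_2,\ldots,y_{h-1}}N\bigl(\phi'(\,\cdot\,,y_2,\ldots,y_{h-1})\bigr).
\]
For each fixed $y_2,\ldots,y_{h-1}$, apply Lemma~\ref{lem:step} to the functions $\phi_y=\phi(\,\cdot\,,y,y_2,\ldots,y_{h-1})$. Averaging completes the proof.
\end{proof}

\subsection{From progressions to nested products}

Fix $k\ge3$ and a $k$-generic element $s\in G$, where $n$ is sufficiently large. Put $m=\lfloor n/(16k+4)\rfloor\ge n/(20k)$ and
\[
\sigma=\min\Bigl(\frac{\sigma_0}{40k},\frac1{4000k^2}\Bigr),\qquad\|f\|_*=\Bigl(\sum_{\chi\in\widehat G}\chi(1)^{-\sigma}\|f^{=\chi}\|_2^2\Bigr)^{1/2}.
\]
This is a norm, and $\|f\|_*\le\|f\|_2$. By an \emph{$E$-entry} we mean a complex function $x\mapsto\rho(x)_{uv}$, where $\rho$ is a unitary matrix representation of $G$ of dimension at most $E$.

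\begin{lem}\label{lem:first}
There are constants $c,C>0$ such that the following holds. Let $0\le j<k$ and $E\ge1$. Suppose that $f_0,\ldots,f_{j-1}$ are $E$-entries, and that $f_j,\ldots,f_{k-1}$ take values in $[-1,1]$. Then
\[
|\Lambda_s(f_0,\ldots,f_{k-1})|\le CE^{k^3}\|f_j\|_*^c.
\]
\end{lem}

\begin{proof}
We divide the argument into four steps.

\medskip\noindent\emph{Step 1: Commuting subgroups.}
As $s$ is $k$-generic, there is an $m$-dimensional subspace $Y$ for which the sum of the subspaces $s^iY$, $|i|\le2k$, is direct. Let $Z$ be a complement of $Y$ that contains $s^iY$ for all $0<|i|\le2k$. Let $K\cong\SL_m(q)$ be the standard subgroup that acts on $Y$ and fixes $Z$. By Theorem~\ref{thm:LS}, the results of the previous subsection apply to $K$.

For $\gamma\in K$, write $\gamma^{(i)}=s^i\gamma s^{-i}$. The map $\gamma-1$ has image in $Y$ and vanishes on $Z$. Therefore $(\gamma-1)s^i(\gamma'-1)=0$ for all $\gamma,\gamma'\in K$ and $0<|i|\le2k$. It follows that the subgroups $K^{(0)},\ldots,K^{(2k)}$ commute with one another. Note also that $K^{(k)}$ fixes $Y$ pointwise.

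\medskip\noindent\emph{Step 2: A change of variables.}
Given $\gamma_1,\ldots,\gamma_k\in K$, let $p_l=\gamma_1\cdots\gamma_l$, with $p_0=1$, and put
\[
\alpha=\prod_{l=0}^kp_l^{(l)},\qquad\beta=\prod_{l=0}^kp_{k-l}^{(l)}.
\]
Replacing $(a,b)$ by $(a\alpha^{-1}s^{-j},\beta b)$ and averaging over $\gamma=(\gamma_1,\ldots,\gamma_k)$, we obtain
\begin{equation}\label{eq:change}
\Lambda_s(f_0,\ldots,f_{k-1})=\E_{a,b}\E_{\gamma}\prod_{i=0}^{k-1}f_i(a\alpha^{-1}s^{i-j}\beta b).
\end{equation}
For $0\le i\le k$, Step 1 gives
\[
\alpha^{-1}s^i\beta=\prod_{l=0}^{i-1}(p_l^{-1})^{(l)}\cdot\prod_{l=i}^{k}(p_l^{-1}p_{k+i-l})^{(l)}\cdot\prod_{l=k+1}^{k+i}p_{k+i-l}^{(l)}\cdot s^i.
\]
If $i\ge1$, this element does not depend on $\gamma_i$. Indeed, in the first and third products all the subscripts are smaller than $i$. In the second product both subscripts are at least $i$, so the common prefix $p_i$ cancels.

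If $i=0$, then in the notation of Lemma~\ref{lem:nested} we get
\[
\alpha^{-1}\beta=\Pi(y_0,\ldots,y_{h-1}):=\prod_{l=0}^{h-1}y_l^{(l)}(y_l^{-1})^{(k-l)}.
\]

\medskip\noindent\emph{Step 3: Applying the box norm bounds.}
Fix $a$ and $b$, and put
\[
\phi_{a,b}(y_0,\ldots,y_{h-1})=f_j\bigl(a\Pi(y_0,\ldots,y_{h-1})b\bigr).
\]
In~\eqref{eq:change}, a factor with $i>j$ does not depend on $\gamma_{i-j}$. A factor with $i<j$ is an $E$-entry, evaluated at a product of fixed elements and of $k(k+1)$ letters $\gamma_l^{\pm1}$. Expanding the matrix products, we write the product of all factors with $i<j$ as a sum of at most $E^{jk(k+1)}\le E^{k^3}$ terms. Each term is a product of functions that are bounded by $1$ and depend on a single variable $\gamma_l$. Hence~\eqref{eq:box} applies to each term. Together with Lemma~\ref{lem:nested} and~\eqref{eq:NQ}, it gives
\[
E^{-k^3}|\Lambda_s(f_0,\ldots,f_{k-1})|\preceq\Xi:=\E_{a,b}\E_{y_1,\ldots,y_{h-1}}Q\bigl(\phi_{a,b}(\,\cdot\,,y_1,\ldots,y_{h-1})\bigr).
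\]

\medskip\noindent\emph{Step 4: Applying the character bound.}
For $y,t\in K$ we have $\Pi(yt,y_1,\ldots)=\Pi(y,y_1,\ldots)\tau$, where $\tau=t^{(0)}(yt^{-1}y^{-1})^{(k)}$. The element $x=a\Pi(y,y_1,\ldots)b$ is uniform when all the variables other than $a$ are fixed. Therefore
\[
\Xi=\E_{y,t}\kappa(t)\,\E_{x,b}f_j(x)f_j(xb^{-1}\tau b)\le\sum_{\chi\in\widehat G}\|f_j^{=\chi}\|_2^2\;\E_{y,t}\kappa(t)\frac{|\chi(\tau)|}{\chi(1)}.
\]
The element $\tau$ preserves $Y$ and acts on it as $t$. If $\supp(t|_Y)\ge m/2$, then $\supp(\tau)\ge m/2$, and Theorem~\ref{thm:LT} gives $|\chi(\tau)|/\chi(1)\le\chi(1)^{-\sigma}$.

Otherwise, $t|_Y$ has an eigenspace of dimension at least $e=\lfloor m/2\rfloor+1$. The eigenvalue lies in $\F_q$, since its Galois conjugates have eigenspaces of the same dimension. There are at most $4q^{e(m-e)}$ subspaces of $Y$ of dimension $e$, so there are at most $q\cdot4q^{e(m-e)}q^{m(m-e)}\le4q^{1+3m^2/4}$ such elements $t$. As $|K|\ge q^{m^2-1}/4$, inequality~\eqref{eq:kappa} shows that their $\kappa$-measure is at most
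\[
8q^{1-m^2/8}\le q^{-m^2/10}\le q^{-\sigma n^2}\le\chi(1)^{-\sigma}.
\]
We conclude that $\Xi\le2\|f_j\|_*^2$, which proves the lemma.
\end{proof}

Next we remove the assumption on $f_0,\ldots,f_{j-1}$. We do so by passing to dual functions, a device familiar from the work of Peluse and Prendiville~\cite{PP}.

\begin{lem}\label{lem:any}
For all $f_0,\ldots,f_{k-1}\colon G\to[-1,1]$ and all $0\le j<k$, we have $|\Lambda_s(f_0,\ldots,f_{k-1})|\preceq\|f_j\|_*$.
\end{lem}

\begin{proof}
Let $\eta=\frac12|\Lambda_s(f_0,\ldots,f_{k-1})|$, which we may assume to be positive. We prove by induction on $i\le j$ that there are a constant $C_i\ge1$ and $\eta^{-C_i}$-entries $e_0,\ldots,e_{i-1}$, such that
\[
|\Lambda_s(e_0,\ldots,e_{i-1},f_i,\ldots,f_{k-1})|\ge\eta^{C_i}.
\]
The case $i=0$ is trivial, and the case $i=j$ together with Lemma~\ref{lem:first} implies the assertion. Since $\eta\le1/2$, constant factors can be absorbed into powers of $\eta$.

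Assume the statement for some $i<j$. Conditioning on $as^ib$, which is uniform in $G$, we find a complex function $\Delta$ with $|\Delta|\le1$ such that for all complex functions $u$,
\[
\Lambda_s(e_0,\ldots,e_{i-1},u,f_{i+1},\ldots,f_{k-1})=\E[u\Delta].
\]
Taking $u=f_i$ shows that $\|\Delta\|_2\ge\eta^{C_i}$. Now let $u$ be the real part or the imaginary part of $\Delta$, whichever has the larger $L^2$ norm. Then $|\E[u\Delta]|\ge\|u\|_2^2\ge\eta^{2C_i}/2$, and Lemma~\ref{lem:first} gives $\|u\|_*^2\ge2\eta^{C'}$ for a constant $C'$.

Put $E=\eta^{-C'/\sigma}$. The characters of degree greater than $E$ contribute at most $\eta^{C'}$ to $\|u\|_*^2$. Hence the projection of $u$ onto the components of degree at most $E$ has squared $L^2$ norm at least $\eta^{C'}$. This projection commutes with complex conjugation, so the same lower bound holds for $\overline\Delta$. By Plancherel's formula,
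\[
\sum_{\dim\rho\le E}\dim\rho\sum_{v,w}\bigl|\E[\rho_{vw}\Delta]\bigr|^2\ge\eta^{C'},
\]
where $\rho$ ranges over the irreducible unitary representations of $G$. By Theorem~\ref{thm:LS}, we have $\sum_{\dim\rho\le E}(\dim\rho)^3\le2E^5$. Thus some $E$-entry $e_i$ satisfies $|\E[e_i\Delta]|^2\ge\eta^{C'}/(2E^5)$. This completes the induction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:control}}

\begin{proof}[Proof of Proposition~\ref{prop:control}]
Let $c_1\leq 1$ and $C_1$ be the constants implicit in Lemma~\ref{lem:any}, and put $P=k+2k^2/c_1$. We may assume that $\|f_i\|_P=1$ for all $i$. Put $\eta=D^{-\sigma/2}$, so that $\|f_j\|_*\le\eta$, and put $M=\eta^{-c_1/(2k)}\ge1$.

Let $f_i'=f_i\cdot1[|f_i|\le M]$. Then $\|f_i'\|_k\le\|f_i\|_k\le1$ and
\[
\|f_i-f_i'\|_2\le\|f_i-f_i'\|_k\le M^{-(P-k)/k}=\eta.
\]
Each term $as^ib$ is uniformly distributed, so H\"older's inequality gives
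\[
|\Lambda_s(f_0,\ldots,f_{k-1})-\Lambda_s(f_0',\ldots,f_{k-1}')|\le k\eta.
\]
Moreover, $\|f_j'/M\|_*\le\|f_j'\|_*\le2\eta$. Applying Lemma~\ref{lem:any} to the functions $f_i'/M$, we get
\[
|\Lambda_s(f_0,\ldots,f_{k-1})|\le k\eta+C_1M^k(2\eta)^{c_1}\le(k+2C_1)D^{-\sigma c_1/4}.\qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thm:main},~\ref{thm:count}, and~\ref{thm:spread}}\label{sec:proofs}

We first prove Theorem~\ref{thm:spread}, and then deduce the other two theorems by restricting to cosets of subgroups.

\subsection{Almost all elements are generic}

\begin{lem}\label{lem:generic}
If $n$ is sufficiently large in terms of $k$, then the proportion of elements of $G$ that are not $k$-generic is at most $q^{-n^2/(80k)}$.
\end{lem}

\begin{proof}
Let $m=\lfloor n/(16k+4)\rfloor\geq n/(20k)$. We expose a uniform $g\in G$ in $2m$ rounds, while building a linearly independent list of vectors. A round begins by appending some vector $v$ outside the span of the list. We then expose $gv,g^2v,\ldots,g^{4k}v$ in turn. A new vector is appended if it lies outside the span of the list; otherwise the round ends and is said to fail. If $m$ rounds do not fail, then the span of their initial vectors shows that $g$ is $k$-generic.

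The list never has more than $2m(4k+1)\le n/2$ vectors. At each step we expose the image of a member of the list whose image was not exposed before. This image is uniform outside the span of the earlier images, so it lies in the span of the list with probability at most $q^{n/2}/(q^n-q^{n/2})\le2q^{-n/2}$. Hence each round fails with conditional probability at most $8kq^{-n/2}$. The probability that at least $m$ rounds fail is at most $4^m(8kq^{-n/2})^m\le q^{-mn/4}$.
\end{proof}

\subsection{Proving Theorem~\ref{thm:spread}}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Let $c_2\le1$, $C_2$, and $P$ be the constants of Proposition~\ref{prop:control}. Put $\epsilon=c_2/(8k)$, and let $\delta,\theta$ be given by Proposition~\ref{prop:model}. Decreasing them, we may assume that $\theta\le1/4$, $\delta\le\epsilon\theta$, and $\delta\le1/(160k^2)$. Put $d_0=\lfloor\theta n\rfloor+1$.

For each $i$, let $f_i^{[d]}$ be given by Proposition~\ref{prop:model} for $1\le d<d_0$, and set $f_i^{[0]}=1$ and $f_i^{[d_0]}=f_i$. As $\|f_i\|_\infty\le q^{\delta n^2}\le q^{\epsilon nd_0}$, both conclusions of that proposition hold for all $0\le d\le d_0$. Write
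\[
f_i=\sum_{d=0}^{d_0}u_{i,d},\qquad u_{i,0}=1,\qquad u_{i,d}=f_i^{[d]}-f_i^{[d-1]}\quad(d\ge1).
\]
Then $\|u_{i,d}\|_P\le2q^{\epsilon nd}$. For $d\ge1$ we have $u_{i,d}\perp\cL_{d-1}$, and so by~\eqref{eq:degree}, $u_{i,d}^{=\chi}=0$ whenever $\chi(1)<q^{nd/4}$.

Expand $\Lambda_s(f_0,\ldots,f_{k-1})$ by multilinearity. The term in which all the second indices vanish equals $1$. There are at most $(d+1)^k$ terms whose largest second index is $d\geq 1$. We apply Proposition~\ref{prop:control} to each of them, with $D=q^{nd/4}$ and with $j$ a position at which this index occurs. We obtain
\[
|\Lambda_s(f_0,\ldots,f_{k-1})-1|\le\sum_{d\ge1}(d+1)^kC_2\,q^{-c_2nd/4}(2q^{\epsilon nd})^k\le q^{-c_2n/16},
\]
provided that $n$ is sufficiently large.

The average over $x,g\in G$ equals $\E_{s\in G}\Lambda_s(f_0,\ldots,f_{k-1})$. For every $s$, we have $0\le\Lambda_s(f_0,\ldots,f_{k-1})\le q^{k\delta n^2}$. By Lemma~\ref{lem:generic}, the elements $s$ that are not $k$-generic add at most $q^{k\delta n^2-n^2/(80k)}\le q^{-n^2/(160k)}$ to the error. Both assertions follow, with $c=c_2/32$.
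\end{proof}

\subsection{Proving Theorems~\ref{thm:main} and~\ref{thm:count}}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\delta$ be as in Theorem~\ref{thm:spread}, and put $c=\delta/4$, so that $\alpha\ge q^{-\delta n^2/4}$. Among all $t$ and all $t$-umvirates $U=zH$, choose one that maximizes
\[
q^{-\delta nt/2}\,\frac{|A\cap U|}{|U|}.
\]
Let $\alpha'=|A\cap U|/|U|$. Comparing with $U=G$, we get $1\ge\alpha'\ge\alpha q^{\delta nt/2}$. Hence $\alpha'\ge\alpha$, $q^{nt}\le\alpha^{-2/\delta}$, and $t\le n/2$.

Identify $H$ with $\SL_{n-t}(q)$, and let $A'=z^{-1}A\cap H$. If $U'$ is a $t'$-umvirate of $H$, then $zU'$ is a $(t+t')$-umvirate of $G$. By maximality, the density of $A'$ in $U'$ is at most $q^{\delta nt'/2}\alpha'\le q^{\delta(n-t)t'}\alpha'$. Thus $A'$ is $\delta$-spread in $H$.

Let $n$ be sufficiently large. By Theorem~\ref{thm:spread}, applied in $H$ to the functions $1_{A'}/\alpha'$, we have $\Lambda_s(1_{A'},\ldots,1_{A'})\ge\alpha^k/2$ for every $s$ that is $k$-generic in $H$. Such elements have order greater than $k$, and by Lemma~\ref{lem:generic} they make up at least half of $H$. Hence at least $\frac14\alpha^k|H|^2$ pairs $(x,g)\in H^2$ give a $k$-term progression in $A'$, and then the pairs $(zx,g)$ give $k$-term progressions in $A$. Finally, $|H|\ge q^{-2nt}|G|\ge\alpha^{4/\delta}|G|$. This proves the theorem with $C=k+8/\delta$.
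\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be a finite simple classical group whose natural module is $\F_q^N$, with $N$ large, and put $n=\lfloor N/2\rfloor-2\ge N/3$. We claim that $G$ has a subgroup $H\cong\SL_n(q)$. In the linear case, take a standard subgroup of $\SL_N(q)$. In the other cases the Witt index is at least $n$, so there are totally singular subspaces $Y,Y'$ of dimension $n$ that are in duality under the form. The group $\SL(Y)$ acts by isometries on $Y\oplus Y'$, and we let it act trivially on the orthogonal complement. In all cases the resulting group is perfect, so it lies in the derived subgroup of the linear group or the isometry group. It fixes a nonzero vector, so it contains no nontrivial scalar. Hence it embeds in $G$.

We have $|G|\le q^{N^2}\le|H|^{10}$. Let $c$ be the constant of Theorem~\ref{thm:count}, and suppose that $A\subseteq G$ has at least $|G|^{1-c/10}$ elements. Then $A$ has density at least $|G|^{-c/10}\ge|H|^{-c}$ in some coset $zH$. By Theorem~\ref{thm:count}, the set $z^{-1}A\cap H$ contains a $k$-term progression, and therefore so does $A$.
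\end{proof}

\end{document}
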